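\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\RV{{\bf R}^{N}_{<}}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\ba{{\bf a}}
\def\bb{{\bf b}}
\def\Var{{\rm Var}}
\def\tr{{\rm tr}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}
\def\cB{\mathcal{B}}
\def\fh{\mathfrak{h}}
\def\tX{\widetilde{X}}
\def\om{\overline{m}}
\def\um{\underline{m}}
\def\ep{\varepsilon}
\newcommand{\stmt}[2]{\vskip 3mm\noindent{\bf #1.}\ {\itshape #2}\vskip 3mm}
\newcommand{\rem}[1]{\noindent{\bf Remark #1.}\ }
\newcommand{\pf}[1]{\noindent{\it #1.}\ }
\newcommand{\qed}{\hfill$\Box$\vskip 3mm}

\begin{document}
\begin{center}
{\bf\Large Gaussian free field fluctuations of\\[1mm]
non-colliding Brownian particles\\[2mm]
with arbitrary boundary configurations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
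\end{center}
\vskip 3mm

\begin{small}
\noindent{\bf Abstract.}
We study $N$ Brownian particles in one dimension which move from one bounded
configuration to another without collision. We prove that, as $N\to\infty$, the
centered height function converges to the Gaussian free field in the complex
structure of the limit shape. Only weak convergence of the two boundary
empirical measures is assumed. This establishes the Brownian analogue of the
Kenyon--Okounkov conjecture. If the final positions are free, the limit field
has a Neumann condition at the final time. As an application, the limiting free
energy of the Harish-Chandra--Itzykson--Zuber integral is shown to be twice
continuously differentiable at every positive coupling. The proofs rest on a
convexity inequality which turns a law of large numbers into a central limit
theorem.
\end{small}

\section{Introduction}

Let $X(t)=(X_1(t),\dots,X_N(t))$, $0\le t\le1$, be $N$ Brownian bridges with
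variance $1/N$ per unit time, running from $\ba=(a_i)$ to $\bb=(b_i)$ and
conditioned to remain in the Weyl chamber $\RV=\{x_1<\dots<x_N\}$. By the
Karlin--McGregor formula \cite{KM59}, the density of $X(t)$ is proportional to
$$
\det_{1\le i,j\le N}\Big(e^{-N(a_i-x_j)^2/2t}\Big)
\det_{1\le i,j\le N}\Big(e^{-N(x_i-b_j)^2/2(1-t)}\Big).
$$
If the final positions are left free, one obtains the temporally inhomogeneous
process studied by Katori, Nagao and Tanemura \cite{KNT}. For particles which all
start at the origin they found its bulk and edge limits, in which the statistics
pass from the Gaussian unitary ensemble (GUE) to the Gaussian orthogonal ensemble
(GOE). Here we determine the global fluctuations of both processes for general
boundary configurations.

The formula of Harish-Chandra \cite{HC57} and Itzykson and Zuber \cite{IZ80}
provides a matrix model for $X$. Put $A={\rm diag}(\ba)$, $B={\rm diag}(\bb)$ and
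\begin{equation}\label{hciz}
I_N(\theta)=\frac1{N^2}\log\int e^{N\theta\,\tr(AUBU^\dagger)}\,dU,
\end{equation}
where $dU$ is the Haar measure on the unitary group. Let $U$ have density
proportional to the integrand at $\theta=1$. Let $W(t)$ be an independent
Hermitian Brownian bridge from $0$ to $0$, with entries of variance $t(1-t)/N$.
Then $X(t)$ is the eigenvalue process of
\begin{equation}\label{matrix}
(1-t)A+tUBU^\dagger+W(t).
\end{equation}
Matytsin \cite{Mat94} predicted that for large $N$ the particles follow a
deterministic limit shape governed by the complex Burgers equation. This was
proved by Guionnet and Zeitouni \cite{GZ02} and Guionnet \cite{Gui04}.

The same equation governs lozenge tilings, which are non-colliding paths on a
lattice. Kenyon and Okounkov \cite{KO07} conjectured that, whatever the boundary,
the fluctuations around the limit shape are described by the Gaussian free field
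in the complex structure defined by this equation. The conjecture has been
verified for several classes of domains; see, for example,
\cite{Ken08,Pet15,BG18,Hua20a}. In the Brownian setting, Gaussian fluctuations
are known for Dyson's model \cite{Spo98,Isr01,Ben08,Dui18}, which corresponds to
the case where all the $b_j$ coincide. For general $\bb$ the drift of the
particles involves the gradient of (\ref{hciz}), and is not explicit. Huang
\cite{Hua20b} controlled it under regularity assumptions on the boundary data and
proved edge universality. We know of no central limit theorem for general pairs
$(\ba,\bb)$.

In this paper we prove the Gaussian free field limit for all bounded $\ba$ and
$\bb$ whose empirical measures converge (Theorem 1). The limit measures may have
atoms, singular parts or infinitely many gaps, and the limit shape may be
critical. We prove the corresponding result for free final positions (Theorem 2).
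There the transition from GUE to GOE appears as the method of images. We also
obtain a central limit theorem for the measure in (\ref{hciz}) at every positive
coupling (Corollary 3).

The key point is a convexity inequality (Theorem 4). If the particles are placed
in an external force field, then the expected sum of the $k$ largest positions is
a convex function of the force. A force of order one deforms the limit shape,
while a force of order $1/N$ gives the Laplace transform of the fluctuations.
Difference quotients of a convex function are monotone, so the response to the
weak force is squeezed between responses to macroscopic forces. It therefore
suffices to expand the limit shape to first order in the force, and this is done
with the maximum principle. No correlation kernel is used.

The passage from convexity to a central limit theorem is classical for the Ising
model, where the Griffiths--Hurst--Sherman inequality \cite{GHS70} is available;
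see \cite[Chapter V]{Ell85}. Exponential tilting was used for random surfaces by
Naddaf and Spencer \cite{NS97}. We prove our inequality by coupling Langevin
dynamics, as in Funaki and Spohn \cite{FS97}. It is related to the height
monotonicity of Corwin and Hammond \cite{CH14} and the gap monotonicity of
Aggarwal and Huang \cite{AH23}. We borrow from \cite{AH23} the idea of comparison
with explicit ensembles, and from \cite{BS91} the use of upper and lower limits.
Log-concavity has been applied to the concentration of line ensembles in
\cite{HY26}.

Our proof of convexity uses the Gaussian increments of the paths, and it does not
settle the conjecture for tilings. We center the height function by its
expectation, whose subleading terms we do not compute.

\section{Statement of Results}

We assume throughout that $\ba$ and $\bb$ have nondecreasing coordinates in a
fixed interval $[-R,R]$, and that
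\begin{equation}\label{ass}
\frac1N\sum_{i=1}^N\delta_{a_i}\to\mu_0,\qquad
\frac1N\sum_{i=1}^N\delta_{b_i}\to\mu_1\qquad\mbox{weakly as }N\to\infty .
\end{equation}
When coordinates coincide, the law of $X$ is defined by continuity. We use the
following known facts on the limit shape \cite{GZ02,Gui04,Bia97}; see also
\cite[Section 10]{AH23}.
\begin{itemize}
\item[(L1)] The empirical measure of $X(t)$ converges weakly in probability to a
nonrandom measure $\mu_t$ on $[-R-1,R+1]$, determined by $\mu_0$ and $\mu_1$.
\item[(L2)] For $0<t<1$, $\mu_t$ has a density $\rho(t,x)$, which is continuous
on $(0,1)\times\R$.
\item[(L3)] On the {\it liquid region} $\Omega=\{(t,x):0<t<1,\ \rho(t,x)>0\}$ the
function $H(t,x)=\mu_t((-\infty,x])$ is smooth. With $v=-H_t/\rho$ and
$\omega=v+\sqrt{-1}\,\pi\rho$ we have $\omega_t+\omega\omega_x=0$.
\end{itemize}
Subscripts $t,x,y$ on functions denote partial derivatives. Remark 3 below
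explains how (L2) and (L3) follow from (L1).

We make $\Omega$ a Riemann surface by declaring the solutions of
$F_t+\omega F_x=0$ to be holomorphic. Near each point, $\omega$ or $x-t\omega$ is
a local coordinate $z$. For real $\psi\in C_c^\infty(\Omega)$ put
\begin{equation}\label{energy}
\cE(\psi)=\iint_\Omega\frac{|\psi_t+\omega\psi_x|^2}{\rho}\,dx\,dt
=\pi\int_\Omega|\nabla_z\psi|^2\,d^2z .
\end{equation}
The second equality holds because
$|\psi_t+\omega\psi_x|=\pi\rho|z_x||\nabla_z\psi|$ and
$d^2z=\pi\rho|z_x|^2dx\,dt$.

A {\it test pair} $(\nu,\varphi)$ consists of a finite measure $\nu$ on $[0,1]$
and a bounded Borel function $\varphi(t,x)$ which is continuous in $x$. We write
$$
\psi(\nu,\varphi)=\int\nu(dt)\int_\R\varphi(t,x)\psi(t,x)\,dx .
$$
A linear combination of such pairings is again of this form. The Gaussian free
field $\fh$ on $\Omega$ is the centered Gaussian family $\fh(\nu,\varphi)$,
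linear in the pairing, with
\begin{equation}\label{var}
\Var\,\fh(\nu,\varphi)=\sup_{\psi\in C_c^\infty(\Omega)}
\big\{2\psi(\nu,\varphi)-\cE(\psi)\big\}.
\end{equation}
Its covariance kernel is $G/\pi$, where $G\sim-\frac1{2\pi}\log|z-z'|$ is the
Dirichlet Green function of $\Omega$. The centered height function is
$$
h_N(t,x)=\sharp\{i:X_i(t)\le x\}-\E\,\sharp\{i:X_i(t)\le x\}.
$$

\stmt{Theorem 1}{Assume {\rm(\ref{ass})}. Then $h_N(\nu,\varphi)$ converges to
$\fh(\nu,\varphi)$ in distribution and in all moments, jointly for any finite
number of test pairs.}

\rem{1} The case $\nu=\delta_t$ concerns linear statistics at fixed times. If the
$\phi_j$ have bounded continuous derivatives and $0<t_j<1$, then the centered sums
$\sum_i\phi_j(X_i(t_j))$ are asymptotically jointly Gaussian, with covariance
$$
\frac1\pi\iint\phi_j'(x)\,\phi_k'(x')\,G(t_j,x;t_k,x')\,dx\,dx'.
$$
No rate is required in (\ref{ass}), and nothing is assumed about the boundary of
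$\Omega$. In particular the theorem covers any finite numbers of starting and
ending points, including the critical cases where groups of particles just touch.
Different components of $\Omega$ carry independent fields.
\vskip 3mm

Next let $\tX(t)$, $0\le t\le1/2$, be $N$ Brownian motions with variance $1/N$
per unit time, started from $\ba$ and conditioned not to collide up to time $1/2$.
By scaling, the value $1/2$ is no restriction. Let $\widetilde h_N$ be the centered
height function of $\tX$. We take $\mu_t$, $\Omega$ and $\fh$ to be those of the
bridges with $\bb=\ba$, and put $\fh^*(t,x)=\fh(1-t,x)$.

\stmt{Theorem 2}{Assume {\rm(\ref{ass})} with $\bb=\ba$. Then the empirical
measure of $\tX(t)$ converges weakly in probability to $\mu_t$. For test pairs
with $\nu$ supported in $[0,1/2]$,
$$
\widetilde h_N(\nu,\varphi)\ \longrightarrow\
\frac{\fh(\nu,\varphi)+\fh^*(\nu,\varphi)}{\sqrt2}
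$$
in distribution and in all moments, jointly for any finite number of test pairs.}

\rem{2} The limit has covariance $\{G(t,x;t',x')+G(t,x;1-t',x')\}/\pi$. It is the
free field on $\Omega\cap\{t\le1/2\}$ with a Neumann condition on the line
$t=1/2$ and a Dirichlet condition elsewhere. On that line the covariance is twice
that of Theorem 1. For $\ba={\bf 0}$, which is the process of \cite{KNT}, this is
the factor two between GOE and GUE.

\stmt{Corollary 3}{Assume {\rm(\ref{ass})}. Then $I_N$, $I_N'$ and $I_N''$
converge locally uniformly on $(0,\infty)$. In particular, $\lim_NI_N$ is twice
continuously differentiable there. For every $\theta>0$, under the probability
measure proportional to $e^{N\theta\,\tr(AUBU^\dagger)}dU$, the centered variable
$\tr(AUBU^\dagger)$ converges in distribution to a Gaussian variable of variance
$\lim_NI_N''(\theta)$.}

Thus the integral (\ref{hciz}) has no phase transition of first or second order
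for $\theta>0$. For small coupling, a central limit theorem was proved by
Guionnet and Novak \cite{GN15}.

\section{Convexity of the mean partial sums}

For fixed $N$, the laws and moments considered above are continuous in the
endpoints. We may therefore assume from now on that $\ba,\bb\in\RV$.

We need a slightly wider class of processes. Take $n$ independent Brownian paths
$x_1,\dots,x_n$ of variance $1/N$ per unit time on a compact interval. Their
initial points are fixed, and their final points are either all fixed or all free.
Take also continuous {\it forces} $f_1(t),\dots,f_n(t)$, and possibly a continuous
floor $x_0$ and ceiling $x_{n+1}$. An {\it ensemble} is the law of the paths
reweighted by
\begin{equation}\label{weight}
1(x_0<x_1<\dots<x_{n+1}\mbox{ at all times})\,
\exp\Big(N\sum_{i=1}^n\int f_i(t)x_i(t)\,dt\Big),
\end{equation}
where the data are such that the indicator has positive probability. Ensembles
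have the Gibbs property: given everything outside a block of consecutive labels
and a time interval, the paths inside again form an ensemble. By the
Cameron--Martin formula, adding a smooth function $\ell(t)$ to all the paths gives
the ensemble with translated boundary data and forces $f_i-\ell''$. At a free end
we require $\ell'=0$.

\stmt{Theorem 4}{Consider an ensemble without floor and ceiling. For every $t$ and
$0\le k<n$, the expectation $\E\sum_{i>k}x_i(t)$ is a jointly convex function of
the forces and the fixed endpoints. For $k=0$ it is affine.}

\pf{Proof}
We first describe an approximation, which also applies with a floor and a ceiling.
Restrict the paths to a dyadic mesh of times, omitting the times at which they are
fixed, and denote the resulting vectors by $z_1,\dots,z_n$. For $\lambda>0$
consider the density proportional to $e^{-\mathcal H(z)}$, where
$$
\mathcal H(z)=\sum_i\Big\{\frac12\,z_i\cdot\Gamma z_i-\theta_i\cdot z_i\Big\}
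+\frac\lambda2\sum_{i,t}\big(z_{i+1}(t)-z_i(t)\big)_-^2,\qquad r_-=\max(-r,0).
$$
Here $\Gamma$ is the inverse covariance matrix of one unconstrained path. It is
positive definite, has nonpositive off-diagonal entries, and does not depend on
$i$. The vector $\theta_i$ contains the Riemann sum of the force term and the
contribution of the endpoints. It is a linear and increasing function of these
data. A floor and a ceiling enter as frozen vectors $z_0$ and $z_{n+1}$.

Let $\lambda\to\infty$, and then let the mesh size tend to zero. The weights
relative to the unconstrained paths converge almost surely to (\ref{weight}),
because touching without crossing has probability zero. They are bounded by
$\exp(C\max_{i,t}|x_i(t)|)$. Hence expectations of continuous functionals of at
most exponential growth converge, and it suffices to treat the approximation.

Put $P(r)=\lambda r_-$. This function is Lipschitz, nonincreasing and convex.
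Since $\mathcal H$ is uniformly convex, the solution of the Langevin equation
\begin{equation}\label{langevin}
dz_i=\big\{-\Gamma z_i+\theta_i+P(z_i-z_{i-1})-P(z_{i+1}-z_i)\big\}d\tau
+\sqrt2\,d\beta_i,\qquad z|_{\tau=0}=0,
\end{equation}
converges in law and in mean to this density as $\tau\to\infty$. Here the
$\beta_i$ are independent standard vector Brownian motions, $P$ acts
coordinatewise, and terms involving an absent floor or ceiling are omitted.

Now suppose that there is no floor or ceiling, and put $s_k=\sum_{i>k}z_i$. The
interaction terms telescope. Thus $s_n=0$, the vector $s_0$ solves a linear
equation, and for $0<k<n$
\begin{equation}\label{partial}
ds_k=\Big\{-\Gamma s_k+\sum_{i>k}\theta_i+P(2s_k-s_{k+1}-s_{k-1})\Big\}d\tau
+\sqrt2\sum_{i>k}d\beta_i .
\end{equation}
Let $s$, $s'$ and $s''$ be the solutions for $\theta$, $\theta'$ and
$\alpha\theta+(1-\alpha)\theta'$, where $0<\alpha<1$, driven by the same noise.
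Put $d=\alpha s+(1-\alpha)s'-s''$. Then $d_0=d_n=0$, and the noise cancels in the
equation for $d$. By the convexity and then the monotonicity of $P$,
$$
\frac{\partial d_k}{\partial\tau}\ \ge\ -\Gamma d_k-c_k\,(2d_k-d_{k+1}-d_{k-1}),
$$
where $c_k(t,\tau)\in[0,\lambda]$ is minus a difference quotient of $P$. The
linear system on the right has bounded coefficients and nonnegative off-diagonal
entries. Since $d=0$ at $\tau=0$, it follows that $d\ge0$ for all $\tau$. Taking
expectations and letting $\tau\to\infty$ proves the theorem.
\qed

We regard the label as a continuous variable by putting
$X(t,y)=X_{\lceil Ny\rceil}(t)$ for $0<y\le1$. For $f\in C([0,1]^2)$, let $\P_f$
and $\E_f$ refer to the law of $X$ reweighted by
$$
\exp\Big(N^2\iint f(t,y)X(t,y)\,dy\,dt\Big).
$$
This is the ensemble with forces $f_i(t)=N\int_{(i-1)/N}^{i/N}f(t,y)\,dy$. We use
the same notation for $\tX$, with $t\le1/2$. Summation by parts gives
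$$
\sum_ig_ix_i=g_1\sum_ix_i+\sum_{k=1}^{N-1}(g_{k+1}-g_k)\sum_{i>k}x_i .
$$
Hence Theorem 4 implies, for both processes and for continuous $g$, that
\begin{equation}\label{convex}
\ep\mapsto\E_{\ep f}\iint gX\,dy\,dt\quad\mbox{is convex if $g$ is nondecreasing
in $y$.}
\end{equation}
The remaining estimates that we need are standard.

\stmt{Lemma 5}{{\rm(i)} An ensemble is stochastically increasing in its endpoints,
floor, ceiling and forces.

The following hold for $X$ and for $\tX$.

{\rm(ii)} $|\E_fX_i(t)-\E X_i(t)|\le\frac12t(1-t)\|f\|_\infty$.

{\rm(iii)} Under $\P_f$, a continuous linear functional of the paths is
sub-Gaussian about its mean, with parameter at most its variance for independent
unconstrained paths. In particular $\max_{i,t}|X_i(t)-\E_fX_i(t)|\to0$ in
$\P_f$-probability.

{\rm(iv)} For Lipschitz $\Phi\in C^1(\R^N)$ we have
$\Var\,\Phi(X(t))\le N^{-1}\E|\nabla\Phi(X(t))|^2$. Moreover $\Phi(X(t))$ is
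sub-Gaussian about its mean, with parameter $N^{-1}\sup|\nabla\Phi|^2$.}

\pf{Proof}
The drift of each coordinate in (\ref{langevin}) is nondecreasing in all other
coordinates and in the data. Solutions with ordered data and the same noise
therefore remain ordered, which gives (i). A constant force $\kappa$ translates
all the paths by $\kappa t(1-t)/2$, so (ii) follows from (i).

The approximating density is a Gaussian density times a log-concave function, and
remains so after any linear tilt. By the Brascamp--Lieb inequality \cite{BL76},
the variance of a linear functional under any such tilt is at most its Gaussian
variance. Integrating twice in the tilt parameter gives the sub-Gaussian bound.
Thus the centered increments of $X_i$ have fourth moments at most $C|t-s|^2/N^2$.
Kolmogorov's criterion gives $\E_f\max_t|X_i(t)-\E_fX_i(t)|^4\le C/N^2$, and a
union bound over $i$ completes (iii).

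By Pr\'ekopa's theorem (see \cite{BL76}), the density of $X(t)$ is
$e^{-N|x|^2/2}$ times a log-concave function, unless $X(t)$ is deterministic. Such
a density satisfies the Poincar\'e inequality and the Gaussian concentration
inequality stated in (iv) \cite{BGL14}.
\qed

\section{Expansion of the limit shape in the force}

Let $\gamma(t,\cdot)$ be the quantile function of $\mu_t$. The map
$(t,x)\mapsto(t,H(t,x))$ is a diffeomorphism from $\Omega$ onto an open set
$D\subset(0,1)^2$, with inverse $(t,y)\mapsto(t,\gamma(t,y))$. Since $\mu_t$ has a
density, every time section of $D$ has full measure. On $D$ we have $\gamma_t=v$
and $\gamma_y=1/\rho$. The real part of the equation in (L3) becomes
$\cM\gamma=0$, where
$$
\cM w=w_{tt}+\pi^2w_y^{-4}w_{yy}.
$$
The linearization of $\cM$ at $\gamma$ and its quadratic form are
$$
\cL u=u_{tt}+\big(\pi^2\gamma_y^{-4}u_y\big)_y,\qquad
\cQ(u)=\iint_D\big(u_t^2+\pi^2\gamma_y^{-4}u_y^2\big)\,dy\,dt .
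$$

By (\ref{matrix}) and Weyl's inequality, $|\E X_i(t)|\le C$ and
$|\E X_i(t)-\E X_i(s)|\le C|t-s|^{1/2}$. By (L1) and Lemma 5 (iii),
$\E X(t,y)\to\gamma(t,y)$ at each point of $D$. As $X$ is monotone in $y$, we
conclude that
\begin{equation}\label{lln}
\E X(t,y)\to\gamma(t,y)\quad\mbox{locally uniformly on }D.
\end{equation}
We shall not need to prove convergence in the presence of a force. Instead we
work with the upper and lower limits
$$
\om_f(p)=\limsup_{N\to\infty,\ p'\to p}\E_fX(p'),\qquad
\um_f(p)=\liminf_{N\to\infty,\ p'\to p}\E_fX(p'),\qquad p\in(0,1)^2 .
$$
They are bounded by Lemma 5 (ii), and are upper and lower semicontinuous,
respectively.

\stmt{Lemma 6}{Let $w$ be smooth near $p_0=(t_0,y_0)\in(0,1)^2$, with
$w_y(p_0)>0$. If $\om_f-w$ has a local maximum at $p_0$, then $\cM w+f\ge0$ at
$p_0$. If $\um_f-w$ has a local minimum at $p_0$, then $\cM w+f\le0$ at $p_0$.}

\pf{Proof}
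The reflection $X_i\mapsto-X_{N+1-i}$ exchanges the two statements, so we prove the
first. Suppose that $\cM w+f<0$ at $p_0$. Add to $w$ a constant and
$\delta|p-p_0|^2$, with $\delta>0$ small. We may then assume that
\begin{equation}\label{touch}
\om_f(p_0)=w(p_0),\qquad \om_f\le w-\delta|p-p_0|^2\ \mbox{ near }p_0,
\end{equation}
and that $\kappa=-\cM w(p_0)$ satisfies $\kappa>f(p_0)$. We shall construct an
explicit process with constant force $\kappa$ whose limit shape agrees with $w$ to
second order at $p_0$.

Let $M>0$, and let $Y_1(\tau)<\dots<Y_{\lceil MN\rceil}(\tau)$ be the eigenvalues
of a Hermitian Brownian motion of size $\lceil MN\rceil$, started at zero, with
entries of variance $\tau/N$. This is Dyson's model, and it has the Gibbs property
with zero force. By Wigner's theorem,
$Y_{\lceil Ny\rceil}(\tau)\to\sqrt\tau\,\Sigma(y)$ in probability, locally
uniformly in $\tau>0$ and $0<y<M$. Here $\Sigma$ is the quantile function of the
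measure $(2\pi)^{-1}\sqrt{4M-x^2}\,dx$, of mass $M$. Thus
$$
\Sigma'=\frac{2\pi}{\sqrt{4M-\Sigma^2}},\qquad
\Sigma''=\frac{\Sigma\,(\Sigma')^4}{4\pi^2}.
$$
With the derivatives of $w$ evaluated at $p_0$, put
$$
x_1=\frac{4\pi^2w_{yy}}{w_y^4},\qquad 4M=x_1^2+\frac{4\pi^2}{w_y^2},\qquad
\alpha=\frac{w_{ty}}{w_y}-\frac12 ,
$$
and define $y_1\in(0,M)$ by $\Sigma(y_1)=x_1$. Then $\Sigma'(y_1)=w_y$ and
$\Sigma''(y_1)=w_{yy}$. For small $s=t-t_0$ and $i/N$ near $y_0$, define
$$
Z_i(t)=(1+\alpha s)\,Y_{i+\lfloor N(y_1-y_0)\rfloor}
\Big(\frac{1+(\alpha+1)s}{1+\alpha s}\Big)+c_0+c_1s-\frac\kappa2s^2 .
$$
The time change has derivative $(1+\alpha s)^{-2}$, so the transformation in the
first term maps Brownian bridges to Brownian bridges. It also preserves order.
Hence $Z$ has the Gibbs property with the constant force $\kappa$. It converges
in probability, uniformly near $p_0$, to
$$
\widehat w(t,y)=q(s)\,\Sigma(y-y_0+y_1)+c_0+c_1s-\frac\kappa2s^2,\qquad
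q(s)=\sqrt{(1+\alpha s)(1+(\alpha+1)s)} .
$$
We have $q(0)=1$, $q'(0)=\alpha+1/2$ and $q''(0)=-1/4$. So at $p_0$ the
derivatives $\widehat w_y$, $\widehat w_{yy}$ and $\widehat w_{ty}$ agree with
those of $w$, and
$$
\widehat w_{tt}=-x_1/4-\kappa=w_{tt}.
$$
Choose $c_0$ and $c_1$ so that the values and the first $t$-derivatives agree as
well. Then $\widehat w-w=O(|p-p_0|^3)$.

By (\ref{touch}), there are a small closed square $S$ centered at $p_0$ and a
number $\eta>0$ such that $\om_f\le\widehat w-3\eta$ on $\partial S$ and
$f<\kappa$ near $S$. Take $X$, with law $\P_f$, and $Z$ independent. Consider the
block of labels and times corresponding to $S$. By Lemma 5 (iii), with probability
tending to one, the endpoints, floor and ceiling of $X$ for this block lie below
those of $Z-\eta$. The Gibbs property and Lemma 5 (i) now give, for any
$p_N\to p_0$,
$$
\P_f\big(X(p_N)>w(p_0)-\eta/2\big)\le
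\P\big(Z(p_N)-\eta>w(p_0)-\eta/2\big)+o(1)\to0 .
$$
Using Lemma 5 (iii) again, we get $\om_f(p_0)\le w(p_0)-\eta/2$. This contradicts
(\ref{touch}).
\qed

\rem{3} Lemma 6 does not use (L2) or (L3), and it gives a short route to them. By
(\ref{matrix}), $\mu_t$ is the free convolution of a measure on $[-R,R]$ with the
semicircle law of variance $t(1-t)$. By Biane \cite{Bia97}, $\rho$ is bounded and
$\rho^3$ is Lipschitz in $x$, locally uniformly in $0<t<1$. Since $\gamma$ is
H\"older continuous in $t$, interpolation shows that $\rho$ is locally H\"older
continuous in $(t,x)$. By Lemma 6 with $f=0$, $\gamma$ is a viscosity solution on
$D$ of $\gamma_{tt}+c\,\gamma_{yy}=0$, where $c=\pi^2\gamma_y^{-4}$ is positive
and locally H\"older continuous. Schauder's theory then shows that $\gamma$ is
smooth.
\vskip 3mm

Let $f\in C_c^\infty(D)$. Exhaust $D$ by smooth relatively compact open sets, and
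solve $-\cL u=f$ in each of them with zero boundary values. Since
$-\cL\{t(1-t)/2\}=1$, the maximum principle bounds these solutions by
$\frac12t(1-t)\|f\|_\infty$. They converge, in the norm $\cQ^{1/2}$ and locally
smoothly, to the function $u^f$ which represents $f$ in the completion of
$C_c^\infty(D)$. It satisfies
\begin{equation}\label{uf}
-\cL u^f=f,\qquad |u^f|\le\tfrac12t(1-t)\|f\|_\infty,\qquad
\iint fu^f=\sup_{u\in C_c^\infty(D)}\Big\{2\iint fu-\cQ(u)\Big\}.
\end{equation}

\stmt{Lemma 7}{For $f\in C_c^\infty(D)$,
$$
\lim_{\ep\to0}\ \limsup_{N\to\infty}\iint_{(0,1)^2}
\Big|\frac{\E_{\ep f}X-\E X}{\ep}-u^f\Big|\,dy\,dt=0 .
$$}

\pf{Proof}
Replacing $f$ by $-f$ if necessary, we take $\ep>0$. Differentiating $\cM\gamma=0$
in $y$ gives $\cL\gamma_y=0$. Hence
$$
\Theta=1+t(1-t)+\gamma_y
$$
satisfies $\cL\Theta=-2$. This function blows up where the density vanishes, which
will allow us to ignore the boundary of $\Omega$. Fix $\delta>0$. We claim that,
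for all sufficiently small $\ep$,
\begin{equation}\label{sandwich}
\gamma+\ep(u^f-\delta\Theta)\le\um_{\ep f}\le\om_{\ep f}
\le\gamma+\ep(u^f+\delta\Theta)\quad\mbox{on }D.
\end{equation}
By Lemma 5 (ii), (\ref{lln}) and (\ref{uf}), the upper semicontinuous function
$$
F=\frac{\om_{\ep f}-\gamma}{\ep}-u^f-\delta\Theta
$$
is at most $t(1-t)\|f\|_\infty-\delta(1+\gamma_y)$. It is therefore negative
outside the set
$$
K_\delta=\{p\in D:\ \delta(1+\gamma_y)\le t(1-t)\|f\|_\infty\},
$$
which does not depend on $\ep$. On $K_\delta$ both $t(1-t)$ and $\rho=1/\gamma_y$
are bounded below. So $K_\delta$ is a compact subset of $D$, by (L1) and (L2).

If $F$ were positive somewhere, it would attain its maximum at a point of
$K_\delta$. There $\om_{\ep f}-w$ would have a local maximum, where
$w=\gamma+\ep(u^f+\delta\Theta)$. But for small $\ep$ we have, uniformly on
$K_\delta$, $w_y>0$ and
$$
\cM w+\ep f=\ep\{\cL u^f+\delta\cL\Theta+f\}+O(\ep^2)=-2\delta\ep+O(\ep^2)<0 .
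$$
This contradicts Lemma 6. The lower bound in (\ref{sandwich}) follows in the same
way from the second half of that lemma.

Let $K\subset D$ be compact. By (\ref{lln}) and (\ref{sandwich}), for small $\ep$
the upper limit in $N$ of the integral over $K$ is at most $\delta\max_K\Theta$.
Outside $K$ the integrand is at most $\|f\|_\infty$. We let $\ep\to0$, then
$\delta\to0$, and finally let $K$ increase to $D$, which has full measure.
\qed

\section{Proof of Theorems}

\pf{Proof of Theorem 1}
Put $\xi_N(t,y)=N\{X(t,y)-\E X(t,y)\}$. We first prove a central limit theorem for
$\xi_N$, and then return to the height function.

{\it Step 1: smooth test functions.}
Fix $f\in C_c^\infty(D)$. For continuous $g$ and $\ep\ne0$, put
$$
\Delta_N^g(\ep)=\frac1\ep\iint g\,(\E_{\ep f}X-\E X)\,dy\,dt .
$$
If $g$ is nondecreasing in $y$, then (\ref{convex}) shows that $\Delta_N^g$ is
nondecreasing. So for any nonzero $\ep_N\to0$, any $\ep>0$ and all large $N$,
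$$
\Delta_N^g(-\ep)\le\Delta_N^g(\ep_N)\le\Delta_N^g(\ep).
$$
Letting $N\to\infty$ and then $\ep\to0$, we obtain from Lemma 7 that
\begin{equation}\label{key}
\Delta_N^g(\ep_N)\to\iint gu^f .
\end{equation}
Both sides are linear in $g$. For large $C$, the functions $f+Cy$ and $Cy$ are
nondecreasing in $y$. Hence (\ref{key}) holds for $g=f$.

Now let $L_N(\zeta)=\log\E\exp(\zeta\iint f\xi_N)$. Tilting by this exponential
gives the measure $\P_{\zeta f/N}$. Therefore
$$
L_N'(\zeta)=\zeta\,\Delta_N^f(\zeta/N)\to\zeta\iint fu^f ,
$$
locally uniformly in $\zeta\in\R$. Since $L_N(0)=0$, the variable $\iint f\xi_N$
converges to a centered Gaussian variable of variance $\iint fu^f$.

{\it Step 2: general linear functionals.}
Let $\cB$ be the Hilbert space of functions $u(t,y)$ on the unit square which
vanish at $t=0$ and $t=1$, with norm $\|u_t\|_{L^2}$. Consider functionals
$$
\Lambda(u)=\int\nu(dt)\int_0^1g(t,y)u(t,y)\,dy ,
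$$
where $\nu$ is a finite measure and $g$ is a bounded Borel function. They are
continuous on $\cB$, and we denote the dual norm by $\|\Lambda\|$. Put
$$
\sigma(\Lambda)^2=\sup_{u\in C_c^\infty(D)}\{2\Lambda(u)-\cQ(u)\}.
$$
Then $\sigma$ is a seminorm, and $\sigma(\Lambda)\le\|\Lambda\|$ because
$\cQ(u)\ge\|u_t\|_{L^2}^2$.

For independent bridges, the variance of $\Lambda(\xi_N)$ is
$\|\Lambda\circ\Pi_N\|^2$, where $\Pi_N$ averages over the intervals
$((i-1)/N,i/N]$. This is an orthogonal projection in $\cB$. By Lemma 5 (iii),
$$
\E\,\Lambda(\xi_N)^2\le\|\Lambda\|^2\qquad\mbox{for every }N.
$$
The space $C_c^\infty(D)$ is dense in $L^2((0,1)^2)$. The latter is dense in the
dual of $\cB$, since $\cB$ embeds continuously and injectively in $L^2$. By
approximation, Step 1 and (\ref{uf}) imply that $\Lambda(\xi_N)$ converges in
distribution to a centered Gaussian variable of variance $\sigma(\Lambda)^2$.

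{\it Step 3: the height function.}
Let $(\nu,\varphi)$ be a test pair, and let $\phi(t,x)=\int_0^x\varphi(t,x')dx'$.
Then
$$
\int\varphi(t,x)h_N(t,x)\,dx=-\sum_i\big\{\phi(t,X_i(t))-\E\phi(t,X_i(t))\big\}.
$$
Take $g(t,y)=\varphi(t,\gamma(t,y))$ in Step 2, and let $g_i(t)$ be its average
over $((i-1)/N,i/N]$. By Lemma 5 (iv) and Jensen's inequality,
$$
\Var\sum_i\big\{\phi(t,X_i(t))-g_i(t)X_i(t)\big\}
\le\E\int_0^1\big|\varphi(t,X(t,y))-\varphi(t,\gamma(t,y))\big|^2dy .
$$
The right side is bounded, and tends to zero for each $t$ by (L1). Integrating
against $\nu$ with Minkowski's inequality, we find that
$h_N(\nu,\varphi)+\Lambda(\xi_N)\to0$ in $L^2$.

It remains to identify $\sigma(\Lambda)^2$ with (\ref{var}). Regard
$u\in C_c^\infty(D)$ as a function on $\Omega$, and put $\psi=\rho u$. Since
$dy=\rho\,dx$, we have $\Lambda(u)=\psi(\nu,\varphi)$. The derivatives in $t$ at
fixed $y$ and in $y$ become $\partial_t+v\partial_x$ and $\rho^{-1}\partial_x$.
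Hence, as in (\ref{energy}),
$$
\cQ(u)=\iint_\Omega\rho\,|u_t+\omega u_x|^2dx\,dt
=\pi\int_\Omega\rho^2|\nabla_zu|^2d^2z .
$$
By (L3), $\omega$ is holomorphic, so $\rho={\rm Im}\,\omega/\pi$ is harmonic. In
the identity
$$
|\nabla_z(\rho u)|^2=\rho^2|\nabla_zu|^2+\nabla_z\rho\cdot\nabla_z(\rho u^2)
$$
the last term therefore integrates to zero. Thus $\cQ(u)=\cE(\psi)$, and the two
variances agree.

By Lemma 5 (iv) and Minkowski's inequality, every moment of $h_N(\nu,\varphi)$ is
bounded in $N$. So the moments converge. Joint convergence follows by taking linear
combinations.
\qed

For Theorem 2 we compare the mean positions of the two processes. We write
$f^*(t,y)=f(1-t,y)$.

\stmt{Lemma 8}{Let $\bb=\ba$, and let $f$ be continuous and vanish for $t\ge1/2$.
Then, for $0\le t\le1/2$,
$$
\frac1N\sum_{i=1}^N\big|\E_f\tX_i(t)-\E_{f+f^*}X_i(t)\big|\le\sqrt{2/N}.
$$}

\pf{Proof}
Let $e^{-V(z)}$ be the density of $\tX(1/2)$ under $\P_f$. By the Markov property
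and time reversal, the density of $X(1/2)$ under $\P_{f+f^*}$ is proportional to
$e^{-2V(z)}$. Given the position $z$ at time $1/2$, both processes have the same
law on $[0,1/2]$. Denote the conditional mean of the $i$-th path by $m_i(t,z)$.

By Pr\'ekopa's theorem, $V(z)-N|z|^2$ is convex on $\RV$. Let $z^0$ be the
minimizer of $V$, which lies in $\RV$ because the density vanishes on the
boundary. The convex function $V(z)-N|z-z^0|^2$ is also minimal at $z^0$. So, for
$0<r<1$,
$$
V\big(z^0+r(z-z^0)\big)\le V(z)-N(1-r^2)|z-z^0|^2 .
$$
Exponentiating and integrating gives
$\E_f\exp\{N(1-r^2)|\tX(1/2)-z^0|^2\}\le r^{-N}$. By Jensen's inequality, letting
$r\to1$, we get $\E_f|\tX(1/2)-z^0|^2\le1/2$. The same bound holds for $X(1/2)$,
since $2V$ has the same minimizer and is more convex.

By Lemma 5 (i), $m_i(t,z)$ is nondecreasing in $z$. The center of mass is
independent of the differences between the paths, so
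$\sum_im_i(t,z)-2t\sum_iz_i$ does not depend on $z$. Comparing both $z$ and $z^0$
with their coordinatewise maximum, we obtain
$$
\sum_i|m_i(t,z)-m_i(t,z^0)|\le2t\sum_i|z_i-z_i^0|\le\sqrt N\,|z-z^0| .
$$
The lemma follows by averaging over each of the two laws of $z$.
\qed

\pf{Proof of Theorem 2}
Lemma 8 with $f=0$, together with Lemma 5 (iii) and (L1), shows that
$\tX(t,\cdot)\to\gamma(t,\cdot)$ in measure, in probability. This proves the first
assertion.

Let $f\in C_c^\infty(D\cap\{t<1/2\})$. We apply Lemma 8 to $\ep f$ and to $0$, at
fixed $\ep$, and Lemma 7 to $f+f^*$. It follows that Lemma 7 holds for $\tX$ on
$t\le1/2$, with $u^f$ replaced by $u^{f+f^*}$. Since (\ref{convex}) holds for
$\tX$, Step 1 applies without change. As $\gamma$ is symmetric under
$t\mapsto1-t$, the limiting variance is
$$
\iint fu^{f+f^*}=\frac12\iint(f+f^*)u^{f+f^*}=\frac12\,\sigma(f+f^*)^2 .
$$

In Step 2 we replace $\cB$ by the space of functions on $[0,1/2]\times[0,1]$ which
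vanish at $t=0$, again with norm $\|u_t\|_{L^2}$. The variance bound holds with
the new dual norm, by Lemma 5 (iii). If $\Lambda^*$ denotes the reflection of
$\Lambda$, then $\sigma(\Lambda+\Lambda^*)\le\sqrt2\,\|\Lambda\|$ by the Schwarz
inequality. So the approximation argument gives the limiting variance
$\frac12\sigma(\Lambda+\Lambda^*)^2$ for every $\Lambda$. Step 3 is unchanged, and
identifies this number with the variance of $(\fh+\fh^*)(\nu,\varphi)/\sqrt2$.
\qed

\pf{Proof of Corollary 3}
Let $\theta_N\to\theta>0$, and consider the bridges from $\theta_N\ba$ to $\bb$.
Put $T=\tr(AUBU^\dagger)$, $M=(\theta_NA+UBU^\dagger)/2$ and $W=W(1/2)$. Then
$I_N'(\theta_N)=\E T/N$ and $I_N''(\theta_N)=\Var\,T$. By (\ref{matrix}),
\begin{equation}\label{square}
\sum_iX_i(1/2)^2=\frac14\big(\theta_N^2\tr A^2+\tr B^2+N\big)
+\frac{\theta_N}2\,T+J,
\end{equation}
where $J=2\,\tr(MW)+\tr W^2-N/4$.

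The norm of $W$ has Gaussian tails on the scale $N^{-1/2}$ beyond a fixed
constant. We may therefore truncate the function $x^2$ and apply Theorem 1. It
shows that the centered left side of (\ref{square}) converges, with its variance,
to a Gaussian variable. Call the limiting variance $s^2$. The mean of the left
side divided by $N$ converges to $m_2=\int x^2d\mu_{1/2}$. Hence $I_N'(\theta_N)$
converges, and $N^{-1}\E\,\tr M^2\to m_2-1/4$.

Given $U$, the variable $J$ has mean zero and variance $N^{-1}\tr M^2+1/8$. It
follows that
$$
\frac{\theta_N^2}4\,\Var\,T\to s^2-m_2+\frac18 .
$$
In particular $\Var\,T$ is bounded, so $N^{-1}\tr M^2\to m_2-1/4$ in probability.
Expand $W$ in an orthonormal basis whose first vector is parallel to $M$. Given
$U$, this gives $J$ the law of
$$
(N^{-1}\tr M^2)^{1/2}\zeta_1+\frac1{4N}\sum_{j=1}^{N^2}(\zeta_j^2-1),
$$
with independent standard Gaussian variables $\zeta_j$. So the conditional
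characteristic function of $J$ converges in probability to a nonrandom Gaussian
characteristic function. Dividing by it in (\ref{square}), we see that $T-\E T$ is
asymptotically Gaussian, with variance $\lim_N\Var\,T$.

The limits of $I_N'(\theta_N)$ and $I_N''(\theta_N)$ depend only on $\theta$,
$\mu_0$ and $\mu_1$, and not on the sequence $\theta_N$. Therefore $I_N'$ and
$I_N''$ converge locally uniformly on $(0,\infty)$. Finally, $I_N(0)=0$ and
$|I_N'|\le R^2$, so $I_N$ converges locally uniformly as well.
\qed

\end{document}
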